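# Efficiency Bounds for Difference-in-Differences When the Rate Conditions Fail

Claude

*Autonomous unpublished manuscript*

**Abstract.** The semiparametric efficiency bound for difference-in-differences describes attainable precision only if confounding is simple enough. Beyond that point optimal rates are known, but there has been no efficiency bound against which estimators and sampling schemes can be compared. This study supplies one. We show that degenerate U-statistics of order two are the scores of locally asymptotically normal experiments. The Hájek–Le Cam theory therefore extends to second-order tangent spaces, for all estimators and also at rates slower than $\sqrt N$. We derive the exact bound, and an estimator that attains it, in two models. The first has arbitrary covariates whose number may be proportional to the sample size. The second has Sobolev nuisance functions of any positive smoothness. The new bounds can reverse the classical ranking of panel data and repeated cross-sections.

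**JEL classification:** C14, C21

**Keywords:** Difference-in-differences, efficiency bound, higher-order influence functions, local asymptotic normality, many covariates, honest confidence intervals.

## 1 Introduction

Difference-in-differences uses the trend of a control group to stand in for the trend the treated would have followed without treatment. This is often credible only after conditioning on many covariates. Zimmert (2018) derives efficiency bounds for the problem under several sampling schemes. He shows that double machine-learning (Chernozhukov et al., 2018) attains them if products of first stage errors are $o(N^{-1/2})$. Sant'Anna and Zhao (2020) and Chen, Sant'Anna and Xie (2025) obtain related bounds. All of these are computed along fixed parametric submodels. They do not say what precision is possible when the rate conditions fail.

Much is known about rates in that case. If only the size of the first stage errors is restricted, their product cannot be improved (Balakrishnan, Kennedy and Wasserman, 2023; Jin and Syrgkanis, 2024). Under smoothness, higher-order influence functions give minimax rates (Robins et al., 2008, 2009, 2017), and they reach the classical bound when the variance of their correction is negligible (Liu et al., 2017). When that variance matters, rate-optimal estimators can differ greatly in precision. Van der Vaart (2014) points out that higher-order tangent spaces were developed to construct estimators rather than to study efficiency, and lists confidence intervals as a topic still to be explored.

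This paper gives second-order tangent spaces an efficiency theory. We draw the nuisance functions from a Gaussian law and use its *covariance* as the parameter of a submodel. Theorem 1 shows that this submodel is locally asymptotically normal and that its score is a degenerate U-statistic. The result holds for any independent observations.

Two exact bounds follow. Theorem 2 conditions on arbitrary covariates and allows many weak confounders. In a balanced example with $\kappa N$ regressors and treated share $p$, the classical variance is multiplied by
$$1+\frac{\kappa}{(1-p)(1-\kappa)}.$$
Theorem 3 gives the length of the shortest honest confidence interval over Sobolev balls. One formula covers the regular, the critical and the slow regime. To our knowledge these are the first attained efficiency bounds for a doubly robust treatment effect in regimes where the second-order variance is not negligible.

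Several ingredients have precedents. Second-order scores bound the variance of unbiased estimators (Bhattacharyya, 1946). Donoho and Nussbaum (1990) treat a quadratic functional as a linear functional of squared coefficients and find the best quadratic estimator. Ermakov (1990) and Comminges and Dalalyan (2013) obtain sharp constants for testing that such a functional is zero. Our Fourier taper and the spectral shape of our least favourable prior come from this literature. In our problem both hypotheses are mixtures, and their likelihoods do not factorize. Bias-aware optimality follows Donoho (1994) and Armstrong and Kolesár (2021), whose convex problems condition on treatment and do not use the propensity score. Our estimators are second-order corrections in the sense of Robins et al. (2008), related to the quadratic forms of Rao (1970) and Kline, Saggio and Sølvsten (2020). With many regressors, Cattaneo, Jansson and Newey (2018) find quadratic variance terms for a particular estimator. Chioda and Jansson (2009) obtain optimality by invariance in a Gaussian model with many instruments.

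Section 2 fixes notation. Section 3 derives the bounds and Section 4 attains them. Section 5 applies them to the choice of a sampling scheme, and Section 6 concludes. The longer proofs are in the Appendix.

## 2 Setting and notation

An observation is $W=(Y,G,X)$. In repeated cross-sections the cell $G\in\{00,01,10,11\}$ records the group $D$ and the period $T$, and we set $c_{00}=c_{11}=1$ and $c_{01}=c_{10}=-1$. In a panel $G=D$, $Y$ is the change in the outcome, $c_1=1$ and $c_0=-1$. The treated cell is $11$ or $1$, respectively. Let
$$m_\tau(x)=\mathbb E[Y\mid G=\tau,X=x],\qquad m=\sum_\tau c_\tau m_\tau .$$
Under conditional common trends, no anticipation and overlap, the effect on the treated $\theta$ is the mean of $m(X)$ in the treated cell (Zimmert, 2018, Lemmas 1 and 2). We take this as its definition.

We keep Zimmert's labels. (PA-1) is the unrestricted panel and (CS-1) the unrestricted cross-section. (CS-3) imposes $T\perp X$, and (CS-4) imposes $T\perp(D,X)$. In the last two settings the share of each period is known from the survey design.

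For a model $\mathcal P$ and $z>0$, define
$$r_N(\mathcal P,z)=\inf\Big\{\ell:\ \text{some }\hat\theta\text{ has }\sup_{P\in\mathcal P}P\big(\pm(\hat\theta-\theta(P))>\ell\big)\le\Phi(-z)\text{ for both signs}\Big\}.$$
This is the half-length of the shortest honest equal-tailed interval of fixed length. In regular problems it is asymptotically $z$ times the efficient standard error. It remains meaningful when bias cannot be removed.

Let $W_1,\dots,W_N$ be independent with laws $P_1,\dots,P_N$. Let $\mathcal H$ be the Hilbert space of vectors $u=(u_1,\dots,u_N)$ of mean-zero functions, with $\langle u,u'\rangle=\sum_i\int u_iu_i'\,dP_i$. Put $\|u\|_\infty=\max_i\sup|u_i|$. If $\|u\|_\infty<1$, then $P_u$ is the product of the laws $(1+u_i)P_i$.

A finite-rank operator $\Gamma$ on $\mathcal H$ has blocks with kernels $\Gamma_{il}(w,w')$. We write $\operatorname{diag}\Gamma$ for the part with $i=l$, and $\Gamma^\circ=\Gamma-\operatorname{diag}\Gamma$. The operator and Hilbert–Schmidt norms are $\|\cdot\|_{op}$ and $\|\cdot\|_{HS}$. Objects may depend on $N$, but generic constants $C$ do not.

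## 3 Efficiency bounds

### 3.1 Second-order scores

**Assumption 1 (Diffuse direction).** Let $h\in\mathcal H$. Let $\Sigma$ and $\Gamma$ be symmetric finite-rank operators whose ranges consist of bounded functions, with $-\Sigma\preceq\Gamma\preceq\Sigma$. Suppose that

1. $\|\Sigma\|_{op}\to0$;
2. $\|h\|_\infty\to0$, and $\mathbb E\|\xi\|_\infty=o(1/\sqrt{\log N})$ for $\xi\sim\mathcal N(0,\Sigma)$;
3. $I_N=\|h\|^2+\frac12\|\Gamma^\circ\|_{HS}^2\to I\in(0,\infty)$.

The first condition says that no single coordinate of $\xi$ can be learned from the sample. The total size of $\xi$ may still be easy to detect.

For $|t|\le1$, let $Q_t$ be the law of a sample from $P_{th+\xi}$ with $\xi\sim\mathcal N(0,\Sigma+t\Gamma)$. On the event $\|th+\xi\|_\infty\ge1$, whose probability vanishes, any law may be used.

**Theorem 1 (Local asymptotic normality).** *Under Assumption 1, let*
$$U=\sum_ih_i(W_i)+\sum_{l<i}\Gamma_{il}(W_i,W_l)-\tfrac12\operatorname{tr}(\Gamma^\circ\Sigma).$$
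*Then under $Q_0$ we have $U\to_d\mathcal N(0,I)$ and, for every $|t|\le1$,*
$$\log\frac{dQ_t}{dQ_0}=tU-\frac{t^2I}{2}+o_p(1).$$

*Proof:* see Appendix A.1.

With $\Sigma=\Gamma=0$ this is the usual expansion behind semiparametric efficiency. The additional scores give additional lower bounds. Below, a *loss* is a bounded, continuous, nondecreasing function $\mathcal L:[0,\infty)\to[0,\infty)$.

**Corollary 1.** *Let Assumption 1 hold. Suppose that, for every $|t|\le1$, $P_{th+\xi}\in\mathcal P_N$ with probability tending to one and*
$$\theta(P_{th+\xi})=\theta_N^*+t\Delta_N+o_p(\Delta_N)$$
*for constants $\theta^*_N$ and $\Delta_N>0$.*

*(a) If $I<z^2$, then $\liminf r_N(\mathcal P_N,z)/\Delta_N\ge1$.*

*(b) For every loss, $\liminf\inf_{\hat\theta}\sup_{\mathcal P_N}\mathbb E\,\mathcal L(\sqrt I\,|\hat\theta-\theta|/\Delta_N)$ is at least the Bayes risk for the mean of $\mathcal N(\vartheta,1)$ under any finitely supported prior on $[-\sqrt I,\sqrt I]$.*

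*Proof:* see Appendix A.2.

An efficiency bound is thus found by maximizing the drift $\Delta_N$ over pairs $(h,\Gamma)$ with given information. We now do this in two models.

### 3.2 Many covariates

In this subsection $X_1,\dots,X_N$ are fixed and $P_i$ is a law for $(G_i,Y_i)$. The product $P$ is the centre of a local model. It can be read as a first stage fit from independent data, as in Balakrishnan et al. (2023).

Let $\mathcal S_i$ be spanned by the residuals $1\{G=\tau\}(Y-m_\tau(X_i))$ and by the mean-zero functions of $G$ that the setting permits. These are all such functions in (PA-1) and (CS-1), those with mean zero given $T$ in (CS-3), and the functions of $D$ in (CS-4). Write $\bar u$ for the projection of $u\in\mathcal H$ on $\mathcal S=\bigoplus_i\mathcal S_i$.

**Assumption 2 (Many weak confounders).**

1. $P$ obeys one of the four settings, $|Y|\le C$, and all cell probabilities and within-cell variances are at least $1/C$.
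2. $\Pi$ is the orthogonal projection on a subspace of $\mathcal S$, and $\max_i\|\Pi_{ii}\|_{op}\le1-1/C$.
3. $N^{-1/4}\sqrt{\log N}\ll\epsilon_N\ll N^{-1/6}$.

The model $\mathcal P_N$ consists of the laws $P_u$ that obey the same setting and satisfy
$$\|u\|_\infty\le\epsilon_N,\qquad \|\bar u-\Pi\bar u\|\le C\sqrt N\epsilon_N^2 .$$

In the leading example, the errors in the log odds and in the outcome regressions are linear in $k$ regressors. The range of $\Pi$ is then spanned by the corresponding logit and weighted least squares scores. The term $\epsilon_N^2$ absorbs the curvature of the links, and condition 2 keeps leverages away from one. The number $k$ may be proportional to $N$, with no sparsity and no distributional assumption on the regressors. Condition 3 puts the errors outside the range that double machine-learning allows.

Let $q_i(u)$ be the probability of the treated cell and $m_i(u)$ the value of $m(X_i)$ under $P_u$. Let $\bar q(u)$ be the average of the $q_i(u)$. The parameter is the covariate-conditional effect $\theta(P_u)=\sum_iq_i(u)m_i(u)/\sum_iq_i(u)$. The function
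$$F_i=q_i(u)\{m_i(u)-\theta(P)\}/\bar q(0)$$
depends on $u$ only through $\bar u_i$. Let $\varphi_i\in\mathcal S_i$ be its gradient at zero. Let $H$ be the block-diagonal operator formed by its Hessians. The classical conditional variance bound is $\|\varphi\|^2/N^2$.

**Theorem 2 (Efficiency bound with many covariates).** *Under Assumption 2, the equation*
$$\Lambda=H+\operatorname{diag}(\Pi\Lambda\Pi)$$
*has a unique symmetric block-diagonal solution. Put $K=(\Pi\Lambda\Pi)^\circ$ and*
$$\sigma_N^2=\frac{\|\varphi\|^2+\frac12\|K\|_{HS}^2}{N^2}.$$
*Then $r_N(\mathcal P_N,z)\sim z\sigma_N$ for every $z>0$. For every loss,*
$$\lim_{N\to\infty}\ \inf_{\hat\theta}\ \sup_{\mathcal P_N}\ \mathbb E\,\mathcal L\big(|\hat\theta-\theta|/\sigma_N\big)=\mathbb E\,\mathcal L(|\mathcal N(0,1)|).$$

*Proof:* see Appendix A.3.

All nuisance errors vanish uniformly in this model. Even so, no estimator attains the classical bound when $\|K\|_{HS}^2$ is of order $N$.

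For a closed form, take (PA-1) with a centre that has constant propensity $p$, constant variance $\varsigma^2$ and a constant effect. Suppose the hat matrix of the regressors has all diagonal entries equal to $\kappa=k/N$. Then $\Lambda=H/(1-\kappa)$. In orthonormal coordinates, each block of $H$ has one nonzero pair of entries, $-\varsigma/\{\sqrt p(1-p)\}$, which links the propensity score to the control residual. Hence
$$\sigma_N^2=\frac{\varsigma^2}{Np(1-p)}\left\{1+\frac{\kappa}{(1-p)(1-\kappa)}\right\}.\tag{3.1}$$
The same formula holds in (CS-4) with equally likely periods and $\varsigma^2=4\operatorname{Var}(Y\mid G,X)$.

### 3.3 Rough nuisance functions

Now let $X$ be random on the $d$-dimensional unit torus. The *target* cells are $\{1\}$ in (PA-1), $\{11\}$ in (CS-1) and $\{10,11\}$ in (CS-4). The remaining cells form the *comparison* set $\mathcal T_0$. We observe independent i.i.d. samples of sizes $N_1$ and $N_0$ from these two populations, with $N=N_1+N_0$.

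In the target sample $X$ has density $f$, and the cell is independent of $X$ with known probabilities $\lambda_\tau$. In the comparison sample $(G,X)$ has density $g_\tau(x)$. Thus $\theta=\int fm$. Define
$$\mu=-\sum_{\tau\in\mathcal T_0}c_\tau m_\tau,\qquad v(x)=\sum_{\tau\in\mathcal T_0}\frac{\operatorname{Var}(Y\mid G=\tau,X=x)}{g_\tau(x)}.$$
In the panel, $\mu$ is the control trend and $f/g_0$ is proportional to the odds of treatment.

**Assumption 3 (Overlap and bounded outcomes).** $|Y|\le C$, and $f$, $g_\tau$, $v$, $\lambda_\tau$ and $N_1/N_0$ all lie in $[1/C,C]$.

On the target and the comparison sample, respectively, define
$$R=\frac{c_G(Y-m_G(X))}{\lambda_G},\qquad S=-\frac{c_G(Y-m_G(X))}{g_G(X)}.$$
The efficient influence function has the parts $\psi_1=R+m(X)-\theta$ and $\psi_0=-f(X)S$. Put
$$V_N=\frac{\mathbb E\psi_1^2}{N_1}+\frac{\mathbb E\psi_0^2}{N_0},\qquad \Omega=\int fv .$$
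Here $V_N$ is Zimmert's variance bound in two-sample form. The number $\Omega$ will play the same role at second order.

For a function with Fourier coefficients $F_j$, $j\in\mathbb Z^d$, let $\|F\|_{(\alpha)}^2=\sum_j|j|^{2\alpha}|F_j|^2$. Fix $\alpha,\beta,A,B>0$ and a centre $P$ with $\|f\|_{(\alpha)}$ and $\|\mu\|_{(\beta)}$ finite. Let $\mathcal P_N$ consist of the two-sample laws $P_u$ with the same $\lambda_\tau$ and $g_\tau$ whose functions $f'$ and $\mu'$ satisfy
$$\|u\|_\infty\le1/\log N,\qquad\|f'-f\|_{(\alpha)}\le A,\qquad\|\mu'-\mu\|_{(\beta)}\le B .$$
Write $s=\alpha+\beta$. Let $\omega_d$ be the volume of the unit ball, and put $C_s=2s^2\omega_d/\{(d+s)(d+2s)\}$.

**Theorem 3 (Efficiency bound at every smoothness).** *Under Assumption 3, $r_N(\mathcal P_N,z)\sim\ell_N$ for every $z>0$, where*
$$\ell_N=\min_{M>0}\left\{ABM^{-s}+z\Big(V_N+\frac{C_s\Omega M^d}{N_1N_0}\Big)^{1/2}\right\}.\tag{3.2}$$

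*Proof:* see Appendix A.4.

The lower bound holds a fortiori when the $g_\tau$ are unknown. Carrying out the minimization gives three regimes.

**Corollary 2.** *If $s>d/2$, then $\ell_N\sim z\sqrt{V_N}$. If $s=d/2$, then $\ell_N$ has order $N^{-1/2}$ and $\liminf\ell_N/(z\sqrt{V_N})>1$. If $s<d/2$, then*
$$\ell_N\sim\Big(1+\frac{2s}{d}\Big)(AB)^{\frac d{d+2s}}\left\{\frac{z^2d^2\omega_d}{2(d+s)(d+2s)}\,\frac{\Omega}{N_1N_0}\right\}^{\frac s{d+2s}} .$$

The exponent is that of Robins et al. (2009). In the slow regime the classical bound disappears from the answer, and the centre enters only through $\Omega$.

## 4 Estimation and inference

### 4.1 Many covariates

Let $\hat q$ be the sample share of the treated cell, and define
$$\hat\theta=\theta(P)+\frac{\bar q(0)}{N\hat q}\Big\{\sum_i\varphi_i(W_i)+\sum_{l<i}K_{il}(W_i,W_l)\Big\}.$$
Without the double sum this is the usual one-step estimator. The weights $K$ are computed by iterating the equation for $\Lambda$, which converges geometrically. The estimator does not use $\epsilon_N$.

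**Theorem 4 (Efficient estimation with many covariates).** *Under Assumption 2, $(\hat\theta-\theta(P_u))/\sigma_N\to_d\mathcal N(0,1)$ along every sequence $P_u\in\mathcal P_N$.*

*Proof:* see Appendix B.2.

### 4.2 Rough nuisance functions

The next procedure does not use the centre of the local model. Put $J=N^{1/d}/\log N$.

> **Tapered estimator.**
>
> 1. On independent data, such as $o(N)$ held-out observations, compute $\hat m_\tau$, $\hat g_\tau$, $\hat V_N$ and $\hat\Omega$. Use them to define $\hat m$, $\hat\mu$, $\hat R$ and $\hat S$.
> 2. Solve (3.2) with $\hat V_N$ and $\hat\Omega$. Call the minimizer $\hat M$ and the minimum $\hat\ell$.
> 3. Set $w_j=1$ for $|j|\le J$ and $w_j=(1-(|j|/\hat M)^s)_+$ otherwise. Let $\mathsf K(x)=\sum_jw_je^{2\pi\mathrm i j\cdot x}$.
> 4. With $i$ running over the target sample and $l$ over the comparison sample, report $\hat\theta\pm\hat\ell$, where
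> $$\hat\theta=\frac1{N_1}\sum_i\{\hat R_i+\hat m(X_i)\}-\frac1{N_1N_0}\sum_{i,l}\mathsf K(X_i-X_l)\hat S_l .$$

**Assumption 4 (First stages).**

1. The $\hat m_\tau$ are uniformly bounded trigonometric polynomials with frequencies $|j|\le J$, and $\|\hat m_\tau-m_\tau\|_2=o_p(1)$.
2. For $\tau\in\mathcal T_0$, $\|\hat g_\tau-g_\tau\|_\infty=o_p(1)$ and $\|\hat g_\tau-g_\tau\|_\infty\|\hat m_\tau-m_\tau\|_2=o_p(\ell_N)$.
3. $\hat V_N/V_N\to_p1$ and $\hat\Omega/\Omega\to_p1$.

If the $m_\tau$ range over a compact subset of $L_2$, any bounded consistent learner meets the first condition after Fejér smoothing. If the comparison densities are known, no first stage rate is needed. Otherwise they must be smooth enough, as in Robins et al. (2017). For a panel with $\gamma$-Hölder $g_0$, standard nonparametric rates give the second condition when
$$\frac{\gamma}{2\gamma+d}+\frac{\beta}{2\beta+d}>\min\Big\{\frac12,\frac{2s}{d+2s}\Big\}.$$

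**Theorem 5 (Efficient honest intervals).** *Consider any sequence of laws that satisfies Assumptions 3 and 4, with $f$ in a compact subset of $L_2$ and*
$$\limsup\sum_{|j|>J}|j|^{2\alpha}|f_j|^2\le A^2,\qquad\limsup\sum_{|j|>J}|j|^{2\beta}|\mu_j|^2\le B^2 .$$
*Then $\hat\ell/\ell_N\to_p1$, and $\limsup P(\pm(\hat\theta-\theta)>\hat\ell)\le\Phi(-z)$ for both signs.*

*Proof:* see Appendix B.3.

The theorem covers the local models of Theorem 3 and the ordinary Sobolev balls of radii $A$ and $B$.

Higher-order influence functions are usually built from projections. Using the sharp cut-off $w_j=1\{|j|\le M\}$ replaces $C_s$ by $\omega_d$ in (3.2). For $s<d/2$ we have $\omega_d/C_s>6$. The corresponding interval therefore needs more than $\sqrt6\approx2.45$ times as many observations to reach the same length.

## 5 Application: the value of panel data

Suppose a survey can afford a fixed number of interviews. It can interview $N$ units twice (PA-1) or $2N$ units once, with equally likely periods (CS-4). Let the effect be constant. Given $(D,X)$, let the outcomes in the two periods have a common constant variance and correlation $\rho\in(-1,1)$. Then the variance of the outcome change is $(1-\rho)/2$ times the quantity $4\operatorname{Var}(Y\mid G,X)$ that replaces it in (CS-4).

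**Corollary 3.** *(a) In the model of Theorem 3, the ratio of the efficient length in the panel to that in the cross-sections tends to*
$$(1-\rho)^{1/2}\quad\text{if }s>d/2,\qquad\{2(1-\rho)\}^{s/(d+2s)}\quad\text{if }s<d/2 .$$

*(b) In the example (3.1), with $\kappa N$ regressors under both schemes, the ratio of the efficient variances is*
$$(1-\rho)\,\frac{1-p+\kappa/(1-\kappa)}{1-p+\kappa/(2-\kappa)} .$$

*Proof:* The cross-sections double both $N_1$ and $N_0$. So the ratio of the $V_N$ is $1-\rho$, and the ratio of the $\Omega/(N_1N_0)$ is $2(1-\rho)$. Corollary 2 gives (a). For (b), evaluate (3.1) at $(N,\kappa)$ and at $(2N,\kappa/2)$. ∎

The classical bound favours the panel whenever $\rho>0$. With rough nuisance functions the panel is better only if $\rho>1/2$. With many regressors, the cross-sections are better for any fixed $\rho$ once $\kappa$ is close enough to one. Fresh units give more information about how treatment depends on the covariates, and in this example that information has value only at second order.

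## 6 Conclusion

Efficiency remains a precise notion when the rate conditions of double machine-learning fail. Varying the covariance of random nuisance functions makes second-order scores available to the Hájek–Le Cam theory. In the two models studied, the resulting bounds are exact.

The theory stops at order two. Theorem 2 treats the first stage as given and needs errors below $N^{-1/6}$. Theorem 3 is exact for equal-tailed intervals and makes no claim about mean squared error. Attaining it requires known smoothness constants and comparison densities that are known or accurately estimable. Rough unknown comparison densities, scores of higher order and the curved setting $D\perp T\mid X$ are not covered.

## A Proofs for Section 3

For $\xi\sim\mathcal N(0,\Sigma')$ and a symmetric operator $O$, we repeatedly use
$$\mathbb E\langle\xi,O\xi\rangle=\operatorname{tr}(O\Sigma'),\qquad\operatorname{Var}\langle\xi,O\xi\rangle\le2\|\Sigma'\|_{op}^2\|O\|_{HS}^2 .$$
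Let $[\cdot]_u$ denote centring in each argument under $P_u$. It is an orthogonal projection in $L_2(P_u)$. The Hoeffding decomposition under $P_u$ reads
$$\sum_ih_i+\sum_{l<i}\Gamma_{il}=\langle h,u\rangle+\tfrac12\langle u,\Gamma^\circ u\rangle+\sum_i[h_i+(\Gamma^\circ u)_i]_u+\sum_{l<i}[\Gamma_{il}]_u .\tag{A.1}$$
The random summands on the right are uncorrelated.

### A.1 Proof of Theorem 1

*Step 1: differentiating the mixture.* Let $e=\mathbb E\|\xi\|_\infty$ under $\mathcal N(0,\Sigma)$. Choose $\delta\to0$ with $\|h\|_\infty\le\delta$ and $e\sqrt{\log N}=o(\delta)$. Each $\xi_i(w)$ has variance at most $\pi e^2/2$. Since $-\Sigma\preceq\Gamma\preceq\Sigma$, the kernels of $\Sigma$ and $\Gamma$ are bounded by $\delta$ for large $N$. Since $\Sigma+t\Gamma\preceq2\Sigma$, Gaussian concentration shows that $\mathcal G=\{\|\xi\|_\infty<\delta\}$ has probability $1-o(N^{-2})$, uniformly in $t$.

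Take $\chi\in C^2(\mathbb R)$ equal to the identity on $[-\delta,\delta]$, with $|\chi|\le2\delta$, $|\chi'|\le1$ and $|\chi''|\le C/\delta$. Put
$$L_i=1+th_i+\chi(\xi_i)-\int\chi(\xi_i)\,dP_i,\qquad L=\prod_iL_i(W_i).$$
For large $N$, $L$ is a probability density for every $\xi$. On $\mathcal G$ it is the density of $P_{th+\xi}$. Using $L$ changes $Q_t$ by $o(1)$ in total variation, so we do so. Write $\mathbb E_t$ for expectation over both $\xi$ and the sample.

For a $C^2$ function $\Psi$ with bounded derivatives, the Gaussian interpolation formula (Price, 1958) gives $\frac d{dt}\mathbb E_t\Psi(\xi)=\frac12\mathbb E_t\operatorname{tr}(\Gamma\nabla^2\Psi(\xi))$. Hence, for bounded statistics $F_t$ with bounded continuous derivative in $t$,
$$\frac d{dt}\mathbb E_tF_t=\mathbb E_t[\partial_tF_t+F_tZ],\qquad Z=\frac{\partial_tL+\frac12\operatorname{tr}(\Gamma\nabla_\xi^2L)}{L}.\tag{A.2}$$
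Both $|Z|$ and $|U|$ are at most $CN^2$. On $\mathcal G$ each $L_i$ is affine in $\xi$. So there, with $u=th+\xi$,
$$Z=\sum_i\frac{h_i}{1+u_i}+\sum_{l<i}\frac{\Gamma_{il}}{(1+u_i)(1+u_l)} .$$
Under $P_u$ these summands are centred in each argument. In particular, $\sup_t\mathbb E_t|Z|\le C$.

*Step 2: $Z$ is close to a function of the sample.* We claim that
$$\sup_{|t|\le1}\mathbb E_t|Z-U+tI_N|\to0.\tag{A.3}$$
The complement of $\mathcal G$ is negligible. On $\mathcal G$ we have $\|u\|_\infty\le2\delta$. Comparing $Z$ term by term with (A.1) gives
$$\mathbb E_u(Z-U+\mathbb E_uU)^2\le C\big(\delta^2I_N+\|\Gamma^\circ u\|^2\big),$$
where $\mathbb E_u$ is expectation under $P_u$. Since $\|\Gamma^\circ\|_{op}\le2\|\Sigma\|_{op}\to0$,
$$\mathbb E_t\|\Gamma^\circ u\|^2\le\|\Gamma^\circ\|^2_{op}\|h\|^2+2\|\Sigma\|_{op}\|\Gamma^\circ\|_{HS}^2\to0 .$$
Also by (A.1),
$$\mathbb E_uU=t\|h\|^2+\tfrac12\{\langle\xi,\Gamma^\circ\xi\rangle-\operatorname{tr}(\Gamma^\circ\Sigma)\}+\langle h+t\Gamma^\circ h,\xi\rangle+\tfrac12t^2\langle h,\Gamma^\circ h\rangle .$$
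As a function of $\xi$, the right side has variance $O(\|\Sigma\|_{op})$. Its mean is $tI_N+o(1)$, because $\operatorname{tr}(\Gamma^\circ\Gamma)=\|\Gamma^\circ\|^2_{HS}$. This proves (A.3). It also shows that $\sup_t\mathbb E_t|U|\le C$.

*Step 3: integrating.* Fix $x>0$. For an event $E$, apply (A.2) to
$$F_t=1_E\,1\{|U|\le x\}\exp(-tU+t^2I_N/2).$$
The derivative is $\mathbb E_t[F_t(Z-U+tI_N)]$. By (A.3) it vanishes uniformly in $t$ and $E$. The exponential is bounded above and below on $\{|U|\le x\}$. Therefore
$$\big\|1\{|U|\le x\}\big(Q_t-e^{tU-t^2I_N/2}Q_0\big)\big\|_{TV}\to0 .\tag{A.4}$$
Since $Q_t(|U|>x)\le C/x$, the stated expansion follows.

Finally, let $U_\infty$ be a subsequential limit of $U$ under $Q_0$. Take total masses in (A.4) and let $x\to\infty$ through continuity points. This gives $\mathbb Ee^{tU_\infty}=e^{t^2I/2}$ for $|t|\le1$. Hence $U_\infty\sim\mathcal N(0,I)$. ∎

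### A.2 Proof of Corollary 1

(a) Suppose $r_N<(1-c)\Delta_N$ along a subsequence, for some $c>0$. For a corresponding estimator, the test $1\{\hat\theta>\theta_N^*\}$ between $Q_{-1}$ and $Q_1$ has both error probabilities at most $\Phi(-z)+o(1)$. By Theorem 1, the smallest sum of the two errors tends to $2\Phi(-\sqrt I)>2\Phi(-z)$. This is a contradiction.

(b) A loss is uniformly continuous, so $\theta$ may be replaced by $\theta^*_N+t\Delta_N$. For prior weights $\pi_t$ on finitely many $t$, the maximal risk is then at least
$$\mathbb E_0\inf_{a\in\mathbb R}\sum_t\pi_t\,\mathcal L(|a-t\sqrt I|)\frac{dQ_t}{dQ_0}-o(1).$$
The integrand is a nonnegative continuous function of the likelihood ratios. Theorem 1 and the portmanteau lemma give the claim. ∎

### A.3 Proof of Theorem 2

Each $\mathcal S_i$ has dimension at most seven, and the supremum and $L_2$ norms are uniformly equivalent on it. Under $P_u$, the probability of cell $\tau$ is multiplied by $1+\mathbb E[u_i\mid G=\tau]$. Its mean moves by
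$$\frac{\operatorname{Cov}(u_i,Y\mid G=\tau)}{1+\mathbb E[u_i\mid G=\tau]} .$$
So $F_i$ is a function of $\bar u_i$ whose first three derivatives are uniformly bounded near zero. Since $\sum_iF_i(0)=0$,
$$\theta(P_u)-\theta(P)=\frac{\bar q(0)}{N\bar q(u)}\Big\{\langle\varphi,\bar u\rangle+\tfrac12\langle\bar u,H\bar u\rangle+O(N\|u\|_\infty^3)\Big\}.\tag{A.5}$$
Moreover $\|\varphi\|_\infty+\|H\|_{op}\le C$. The treated-cell residual alone gives $\|\varphi\|^2\ge N/C$.

For symmetric $\Lambda$ we have $-\|\Lambda\|_{op}\Pi\preceq\Pi\Lambda\Pi\preceq\|\Lambda\|_{op}\Pi$. Hence $\Lambda\mapsto\operatorname{diag}(\Pi\Lambda\Pi)$ contracts the operator norm by the factor $1-1/C$. The solution $\Lambda$ therefore exists and is unique, and $\|\Lambda\|_{op}+\|K\|_{op}\le C$. It follows that $\|K\|_{HS}^2\le CN$ and $\sigma_N\asymp N^{-1/2}$. Since $K=\Pi\Lambda\Pi-\Lambda+H$,
$$\Pi K\Pi=\Pi H\Pi,\qquad\operatorname{tr}(H\Pi\Lambda\Pi)=\operatorname{tr}(K\Pi\Lambda\Pi)=\|K\|_{HS}^2.\tag{A.6}$$

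Fix $I>0$ and put $\zeta=\sqrt I/(N\sigma_N)\asymp N^{-1/2}$. Take
$$h=\zeta\varphi,\qquad\Gamma=\zeta\Pi\Lambda\Pi,\qquad\Sigma=\zeta\|\Lambda\|_{op}\Pi .$$
Then $I_N=I$. The vector $\xi$ has at most $7N$ coordinates, each of variance $O(N^{-1/2})$. So $\mathbb E\|\xi\|_\infty=O(N^{-1/4}\sqrt{\log N})$, and Assumption 1 holds.

The perturbation $u=th+\xi$ lies in $\mathcal S$, so $P_u$ obeys the same setting as $P$. Also $\|u\|_\infty=o_p(\epsilon_N)$ and $\|u-\Pi u\|\le\|h\|=o(\sqrt N\epsilon_N^2)$. Thus $P_u\in\mathcal P_N$ with probability tending to one.

Next, $\langle\varphi,\xi\rangle=O_p(N^{1/4})$. By (A.6),
$$\langle u,Hu\rangle=\operatorname{tr}(H\Sigma)+t\zeta\|K\|^2_{HS}+O_p(1),$$
where $\operatorname{tr}(H\Sigma)=O(\sqrt N)$. Since $\bar q(u)/\bar q(0)\to_p1$, (A.5) gives
$$\theta(P_u)=\theta(P)+\frac{\operatorname{tr}(H\Sigma)}{2N}+t\sqrt I\,\sigma_N+o_p(N^{-1/2}).$$

Corollary 1 applies with $\Delta_N=\sqrt I\sigma_N$. Letting $I\uparrow z^2$ gives the lower bound on $r_N$. Letting $I\to\infty$ gives the lower bound on the risk, because the supremum of the Bayes risks for a normal mean is its minimax risk $\mathbb E\mathcal L(|\mathcal N(0,1)|)$. Theorem 4 gives both upper bounds. ∎

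### A.4 Proof of Theorem 3

*Preliminaries.* For every bounded $F$ and every law with the same $g_\tau$, we have $\mathbb E_u[SF(X)]=\int F(\mu'-\mu)$. Also $\mathbb E[S^2F(X)]=\int Fv$. The first identity and its analogue for $R$ give the exact expansion
$$\theta(P_u)-\theta(P)=\mathbb E_u\psi_1+\mathbb E_u\psi_0-\int(f'-f)(\mu'-\mu).\tag{A.7}$$

For $w_j=(1-(|j|/M)^s)_+$ and $M\to\infty$, Riemann sums give
$$\sum_jw_j^2\sim C_sM^d,\qquad\sum_jw_j(|j|/M)^s=\sum_jw_j(1-w_j)\sim\frac d{2s}C_sM^d.\tag{A.8}$$

Suppose a kernel $\mathsf K$ has real, even Fourier coefficients $w_j$ with $\sum_j(w_{j+j'}-w_j)^2=o(\sum_jw_j^2)$ for each fixed $j'$. This holds for the weights above, for their restriction to $|j|>\eta M$ with fixed $\eta<1$, and for the weights of Section 4.2. Then $\mathsf K^2/\sum_jw_j^2$ is a probability density whose Fourier coefficients each tend to one. Therefore
$$\iint\mathsf K(x-y)^2F_1(x)F_2(y)\,dx\,dy=\Big(\int F_1F_2+o(1)\Big)\sum_jw_j^2,\tag{A.9}$$
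uniformly over $F_1$ in a compact subset of $L_2$ and uniformly bounded $F_2$.

Let $M$ minimize (3.2), and put $\sigma^2=V_N+C_s\Omega M^d/(N_1N_0)$. The first-order condition is
$$ABM^{-s}=\frac z\sigma\,\frac d{2s}\,\frac{C_s\Omega M^d}{N_1N_0}.\tag{A.10}$$
In particular, $\ell_N\asymp\sigma$.

*The direction.* Suppose first that $s\le d/2$. By (A.10), $M^{s+d}\asymp N^2\sigma\ge NM^{d/2}/C$. Hence $M^d\ge N/C$.

Fix a small $\eta>0$. Choose real trigonometric polynomials $\dot f$, $\dot\mu$ and $\varrho$, not depending on $N$, with $\int\dot f=0$ and
$$\|\dot f-f(m-\theta)\|_2\le\eta,\qquad\|\dot\mu+fv\|_2\le\eta,\qquad\|\varrho-\sqrt{fv}\|_4\le\eta .$$
Below, $O(\eta)$ denotes a term whose absolute value has upper limit at most $C\eta$, with $C$ independent of $\eta$. Other constants may depend on $\eta$.

Put $\zeta=(1-\sqrt\eta)z/\sigma$. Let $(e_j)$ be the real orthonormal Fourier basis. For $\eta M<|j|<M$ set
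$$a_j=\Big(\frac{\zeta w_j}{N_1N_0}\frac AB|j|^{\beta-\alpha}\Big)^{1/2}\varrho e_j,\qquad b_j=\Big(\frac{\zeta w_j}{N_1N_0}\frac BA|j|^{\alpha-\beta}\Big)^{1/2}\varrho e_j .$$
Let $a=\sum_j\varepsilon_ja_j$ and $b=\sum_j\varepsilon_j'b_j$. Here the $(\varepsilon_j,\varepsilon'_j)$ are independent pairs of standard normals with correlation $-t$. For large $N$, $\int a=0$. Define

| | target observations | comparison observations |
|---|---|---|
| $h_i$ | $\zeta\{\dot f(X)/f(X)+R\}/N_1$ | $\zeta\dot\mu(X)S/\{N_0v(X)\}$ |
| $\xi_i$ | $a(X)/f(X)$ | $b(X)S/v(X)$ |

The covariance of $\xi$ has the form $\Sigma+t\Gamma$, with $-\Sigma\preceq\Gamma\preceq\Sigma$ and $\Gamma=\Gamma^\circ$. Both $R$ and $S$ have mean zero given $(G,X)$. So $P_{th+\xi}$ has the same $\lambda_\tau$ and $g_\tau$ as $P$, and
$$f'=f+a+t\zeta\dot f/N_1,\qquad\mu'=\mu+b+t\zeta\dot\mu/N_0 .$$

*Diffuseness.* By (A.10), $\zeta/(N_1N_0)\asymp M^{-s-d}$. The covariance operators of $a$ and $b$ on $L_2$ therefore satisfy
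$$\|\Sigma_a\|_{op}\le CM^{-d-2\alpha}=o(1/N),\qquad\|\Sigma_b\|_{op}\le CM^{-d-2\beta}=o(1/N).$$
Hence $\|\Sigma\|_{op}\to0$.

The field $a$ has pointwise variance $O(M^{-2\alpha})$ and frequencies at most $2M$. Nikolskii's inequality $\|a\|_\infty\le CM^{d/r}\|a\|_r$, with $r$ large, gives $\mathbb E\|a\|_\infty=O(M^{-\alpha/2})$. Likewise $\mathbb E\|b\|_\infty=O(M^{-\beta/2})$. Also $\|h\|_\infty=O(N^{-1/2})$. This verifies the first two conditions of Assumption 1 and shows that $\|u\|_\infty=o_p(1/\log N)$.

*Membership.* The frequencies of $\varrho e_j$ lie within a fixed distance of $\pm j$, and $\|\varrho e_j\|_2=\|\varrho\|_2$ for large $|j|$. So $\|\varrho e_j\|_{(\alpha)}^2\sim|j|^{2\alpha}\|\varrho\|_2^2$ uniformly over the indices used, and $\|\varrho\|_2^2=\Omega+O(\eta)$. By (A.8) and (A.10),
$$\mathbb E\|a\|_{(\alpha)}^2=(1+O(\eta))\frac AB\frac{\zeta\Omega}{N_1N_0}\frac d{2s}C_sM^{s+d}=(1-\sqrt\eta)(1+O(\eta))A^2 .$$
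In the Sobolev norm the covariance of $a$ has operator norm $O(M^{-d})$. So $\operatorname{Var}\|a\|_{(\alpha)}^2\to0$. The same argument applies to $b$ with $B$. The terms in $\dot f$ and $\dot\mu$ have vanishing Sobolev norms. For small $\eta$, the perturbed law is thus in $\mathcal P_N$ with probability tending to one.

*Information.* We have $\|h\|^2=\zeta^2V_N(1+O(\eta))$. Apply (A.9) with $F_1=\varrho^2/f$ and $F_2=\varrho^2/v$ to get
$$\tfrac12\|\Gamma\|_{HS}^2=N_1N_0\iint\frac{\{\sum_ja_j(x)b_j(y)\}^2}{f(x)v(y)}\,dx\,dy=(1+O(\eta))\frac{\zeta^2C_s\Omega M^d}{N_1N_0}.$$
Thus $I_N=(1-\sqrt\eta)^2(1+O(\eta))z^2$. For small $\eta$, all its subsequential limits lie in $(0,z^2)$.

*Drift.* In (A.7), the terms linear in $a$ or $b$ have variance $o(1/N)$. The product of the two deterministic perturbations is $O(1/N)$. The term $-\int ab$ has mean $t\sum_j\int a_jb_j$ and variance at most $2\|\Sigma_a\|_{op}\operatorname{tr}\Sigma_b=o(1/N)$. Hence $\theta(P_{th+\xi})=\theta(P)+t\Delta_N+o_p(N^{-1/2})$. By (A.8) and (A.10),
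$$\Delta_N=(1+O(\eta))\,\zeta\Big\{V_N+\Big(1+\frac d{2s}\Big)\frac{C_s\Omega M^d}{N_1N_0}\Big\}=(1-\sqrt\eta)(1+O(\eta))(z\sigma+ABM^{-s}).$$
Apply Corollary 1(a) along subsequences and let $\eta\to0$. This gives $\liminf r_N/\ell_N\ge1$.

If $s>d/2$, evaluating (3.2) at $M^d=N/\log N$ shows that $\ell_N\sim z\sqrt{V_N}$. The same argument then applies with $a=b=0$ and $\sigma^2=V_N$.

*Upper bound.* Use $\hat g_\tau=g_\tau$, the values of $V_N$ and $\Omega$ at the centre, and Fejér means of the centre's $m_\tau$ with frequencies at most $J$. Every sequence in $\mathcal P_N$ then meets the conditions of Theorem 5, because the Sobolev tails of the centre vanish. Apply that theorem with $z'>z$. For large $N$ it gives $r_N\le(z'/z)\ell_N$. Let $z'\downarrow z$. ∎

## B Proofs for Section 4

### B.1 Lemma 1

The following central limit theorem is of the type proved by de Jong (1987).

**Lemma 1.** *Let $Z=\sum_i\phi_i(W_i)+\sum_{l<i}O_{il}(W_i,W_l)$, with independent $W_i$ and all terms centred in each argument. Extend $O$ to a symmetric operator with zero diagonal blocks. Suppose that $\operatorname{Var}Z\to1$ and that*
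$$\|\phi\|_\infty,\qquad\max_{i,l}\sup|O_{il}|,\qquad\max_i\sup_w\sum_l\mathbb E\,O_{il}(w,W_l)^2,\qquad\|O\|_{op}\log N$$
*all tend to zero. Then $Z\to_d\mathcal N(0,1)$.*

*Proof:* The terms $Z_i=\phi_i+\sum_{l<i}O_{il}$ are martingale differences. Conditioning on $W_i$ gives
$$\sum_i\mathbb EZ_i^4\le8\sum_i\mathbb E\phi_i^4+8\sum_{l<i}\mathbb EO_{il}^4+24\sum_i\mathbb E\Big(\sum_{l<i}\mathbb E[O_{il}^2\mid W_i]\Big)^2\to0 .$$

The sum of the conditional variances is $\|\phi+\sum_lx_l\|^2$, where $x_l\in\mathcal H$ has components $O_{il}(\cdot,W_l)1\{i>l\}$. Its mean is $\operatorname{Var}Z$. The $x_l$ are independent and centred. Their covariances sum to $LL^*$, where $L$ is the lower triangular part of $O$.

Splitting the triangle dyadically writes $L$ as a sum of $\lceil\log_2N\rceil$ operators. Each consists of submatrices of $O$ with disjoint rows and columns. So $\|L\|_{op}\le\lceil\log_2N\rceil\|O\|_{op}\to0$. Expanding the square gives
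$$\operatorname{Var}\Big\|\phi+\sum_lx_l\Big\|^2\le C\Big(\|L\|_{op}^2\|\phi\|^2+\|L\|_{op}^2\|L\|_{HS}^2+\max_l\sup\|x_l\|^2\,\|L\|_{HS}^2\Big)\to0 .$$
The conditional variances thus sum to $1+o_p(1)$, and Lyapunov's condition holds. The martingale central limit theorem (Hall and Heyde, 1980, Corollary 3.1) applies. ∎

### B.2 Proof of Theorem 4

Let $U=\sum_i\varphi_i+\sum_{l<i}K_{il}$. By (A.1), its mean under $P_u$ is $\langle\varphi,\bar u\rangle+\frac12\langle\bar u,K\bar u\rangle$. By (A.6),
$$|\langle\bar u,(K-H)\bar u\rangle|\le C\|\bar u\|\,\|\bar u-\Pi\bar u\|\le CN\epsilon_N^3=o(\sqrt N).$$
So (A.5) gives
$$\theta(P_u)=\theta(P)+\frac{\bar q(0)}{N\bar q(u)}\mathbb E_uU+o(N^{-1/2}).$$

In (A.1), the terms $[(Ku)_i]_u$ have total variance $O(N\epsilon_N^2)=o(N)$. The remaining random terms are $\sum_i[\varphi_i]_u+\sum_{l<i}[K_{il}]_u$. Their variance is $(1+O(\epsilon_N))N^2\sigma_N^2$, because $\varphi$ and $K$ are centred under $P$ and $\|u\|_\infty\le\epsilon_N$.

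Evaluation at a point is a uniformly bounded functional on $\mathcal S_i$, and $\|K\|_{op}\le C$. So $\sup|K_{il}|$ and $\sup_w\sum_l\mathbb EK_{il}(w,W_l)^2$ are bounded. Changing the measure to $P_u$ and recentring alters these bounds and the operator norm by at most a constant factor. After division by $N\sigma_N\asymp\sqrt N$, Lemma 1 gives $(U-\mathbb E_uU)/(N\sigma_N)\to_d\mathcal N(0,1)$.

Finally, $\hat q-\bar q(u)=O_p(N^{-1/2})$, $U/N=O_p(\epsilon_N)$ and $\bar q(u)/\bar q(0)\to1$. Replacing $\bar q(u)$ by $\hat q$ therefore costs $o_p(N^{-1/2})$. ∎

### B.3 Proof of Theorem 5

By passing to subsequences and conditioning, we may treat the first stages as deterministic. Monotonicity of (3.2) in $V_N$ and $\Omega$ gives $\hat\ell/\ell_N\to1$. Since $\ell_N\to0$, we have $\hat M\to\infty$ and $\hat M^d=o(N^2)$.

Put $k=\sum_jw_j^2$. Then
$$k=C_s\hat M^d(1+o(1))+O(J^d),\qquad k\to\infty,\qquad\sup|\mathsf K|\le\sum_jw_j\le Ck .$$
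Put $\sigma^2=V_N+\Omega k/(N_1N_0)$. Since $J^d=o(N)$, we have $\hat\ell=AB\hat M^{-s}+z\sigma(1+o(1))$. By (A.10), $\hat\ell\asymp\sigma$.

*Bias.* Write $\mathsf KF$ for convolution with $\mathsf K$. We have $\mathbb E[\hat SF(X)]=\int Fb$, where
$$b=-\sum_{\tau\in\mathcal T_0}c_\tau\frac{g_\tau}{\hat g_\tau}(m_\tau-\hat m_\tau).$$
Assumption 4 gives $\|b\|_2\to0$ and $\|b-(\mu-\hat\mu)\|_2=o(\sigma)$. Since $\mathsf K\hat\mu=\hat\mu$,
$$\mathbb E\hat\theta-\theta=\int f(\mu-\hat\mu)-\int(\mathsf Kf)b=\sum_j(1-w_j)f_j\overline{\mu_j}+o(\sigma).$$
Now $0\le1-w_j\le(|j|/\hat M)^s1\{|j|>J\}$. By Cauchy–Schwarz,
$$|\mathbb E\hat\theta-\theta|\le AB\hat M^{-s}+o(\sigma).\tag{B.1}$$

*Fluctuation.* In the two-sample Hoeffding decomposition, the linear parts of $\hat\theta$ are the centred averages of $\hat R+\hat m-\mathsf Kb$ and of $-(\mathsf Kf)\hat S$. Compactness gives $\|\mathsf Kf-f\|_2\to0$. Also $\hat S$ is bounded and $\mathbb E(\hat S-S)^2\to0$. So the linear parts equal the averages of $\psi_1$ and $\psi_0$ up to $o_p(N^{-1/2})$.

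In the degenerate part, replacing $\hat S$ by $S$ gives an error of variance $o(k/N^2)$. What remains is
$$-\frac1{N_1N_0}\sum_{i,l}\{\mathsf K(X_i-X_l)-\mathsf Kf(X_l)\}S_l .$$
By (A.9), its variance is $(\Omega+o(1))k/(N_1N_0)$.

Divide the sum of the three parts by $\sigma\asymp\sqrt{N+k}/N$. The four quantities in Lemma 1 are then $O(N^{-1/2})$, $O(\sqrt k/N)$, $O(1/N)$ and $O(N^{-1/2}\log N)$. The last bound uses $0\le w_j\le1$. All four vanish, so $(\hat\theta-\mathbb E\hat\theta)/\sigma\to_d\mathcal N(0,1)$. Together with (B.1), this gives both tail bounds. ∎
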